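\documentclass[a4paper,conference,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\Bohr}{\mathrm{Bohr}}
\newcommand{\tX}{\tilde X}
\newcommand{\tY}{\tilde Y}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Polarization and Three-Term Progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, channel polarization is used to improve the bound in Roth's theorem. Two subsets of a finite abelian group are viewed as the noises of two additive channels, and are chosen to minimize a penalized functional. It is shown that, under repeated polar transforms, (i) the information still to be gained from one more channel use decays like the inverse of the number of uses, (ii) the total information therefore grows only logarithmically, and (iii) the noise is almost invariant under a Bohr set of small rank. It follows that a subset of $\{1,\dots,N\}$ with no three-term arithmetic progression has at most $CN\exp(-c(\log N)^{1/5}(\log\log N)^{-2/5})$ elements. The best earlier exponent known to us is $1/6$. An application to Bogolyubov's lemma in arbitrary finite abelian groups is also given.
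\end{abstract}

\section{Introduction}
Ar{\i}kan's transform \cite{ari} turns two channel uses into a worse channel and a better one, and conserves the total mutual information. Abbe and Telatar \cite{at} applied it to multiple access channels (MACs) with $m$ binary inputs, that is, to channels with input group $\F_2^m$. Their analysis has two parts. The conservation law forces the transformed channels to become extremal, in the sense that a further transform hardly changes them. An extremal channel is then shown to be linear: its output determines some linear forms of the input and essentially nothing else.

In this paper, we carry this idea to a problem outside coding theory. Let $r_3(N)$ be the largest size of a subset of $\{1,\dots,N\}$ with no solution to $x+y=2z$, $x\ne y$. Roth \cite{roth} proved that $r_3(N)=o(N)$, and Behrend \cite{beh} that $r_3(N)\ge N\exp(-C(\log N)^{1/2})$. Kelley and Meka \cite{km} obtained the first upper bound of the same shape, $r_3(N)\le N\exp(-c(\log N)^{\beta})$, with $\beta=1/12$. Bloom and Sisask \cite{bs2} raised the exponent to $1/9$, and Raghavan \cite{rag} to $1/6-o(1)$, which is the best value known to us. We prove that
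\[
r_3(N)\le CN\exp\bigl(-c(\log N)^{1/5}(\log\log N)^{-2/5}\bigr).
\]
This does not determine the correct exponent, which is now confined to $[1/5,1/2]$.

The three papers \cite{km,bs2,rag} proceed by density increments. For a progression-free set $A$, they first show that the number of ways to write $x$ as a difference of elements of $A$ has a large high moment. They then ``sift'' $A$, by intersecting translates of it, to get two sets whose differences are mostly popular. Finally, they apply the almost-periodicity method of Croot and Sisask \cite{cs} to these sets to find a Bohr set on which $A$ is denser.

In contrast to these works, we do not use the sifted sets themselves, or an almost-periodicity theorem. We take the \emph{best} pair of sets, for a functional which rewards popular differences and penalizes small size, and we polarize the associated channels. The transform produces competitors for this pair, and sifting serves to repair the small dependence that the transform introduces. Since no competitor can win, the channels become extremal quickly. As in \cite{at}, extremality then gives linear structure, with characters in place of linear forms. For a set of density $e^{-d}$, one increment costs $O(d^3\log d)$ new characters.

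Finally, we give a second application. For a set $A$ of density $e^{-d}$ in any finite abelian group, with $d\ge2$, the set $2A-2A$ contains a Bohr set of rank $O(d^2\log d)$. The method of Sanders \cite{san} gives $O(d^4)$. The exponent was recently lowered to $3$ by Fei \cite{fei} and by Hosseini, Kelley and Lovett \cite{hkl}, whose main results are stated for $\F_2^n$. In $\F_2^n$, the exponent $2$ has been reached with more summands: eight in \cite{hkl}, and twelve in the work of Polcyn, Reiher and Schoen \cite{prs}.

\section{Polarization Process for Pairs of Sets}\label{cons}
Throughout, $G$ is a finite abelian group and logarithms are natural. The letters $C,c$ denote positive absolute constants which may change from line to line, and a subscript indicates dependence on a parameter. We write $\mu_S$ for the uniform distribution on $S$, and $D(\cdot\|\cdot)$ for relative entropy.

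Let $E,F\subseteq G$ be nonempty, and let $X,Y$ be independent and uniform on $E,F$. Consider the channels $t\to t+X$ and $t\to t+Y$. When $G=\F_2^m$, these are $m$-user MACs in the sense of \cite{at}. Ar{\i}kan's transform sends $U_1+U_2$ over the first and $U_2$ over the second. The resulting channels are equivalent to
\[
P^-:\ t\to t+X-Y,\qquad P^+:\ t\to (t+X,\,t+Y).
\]
For an input $T$ uniform on $G$, their mutual informations are $I(T+X;T+Y)$ and $I(T;T+X,T+Y)$. We follow these two quantities while the receiver accumulates outputs of $P^+$, and we allow the input to be confined to a subset.

\begin{definition}\label{proc}
Let $B'\subseteq G$ be nonempty and let $T$ be uniform on $B'$. Let $X_i,Y_i$, $i\ge1$, be copies of $X,Y$, all these variables being independent. Put
\[
Z_n:=(T+X_i,\,T+Y_i)_{1\le i\le n},\qquad \tX:=T+X,\qquad \tY:=T+Y,
\]
where $Z_0$ is constant, and define
\[
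a_n:=H(\tX|Z_n)-\log|E|,\qquad b_n:=H(\tY|Z_n)-\log|F|,\qquad g_n:=a_n+b_n,\qquad \e_n:=I(\tX;\tY|Z_n).
\]
\end{definition}
Note that $a_n=I(T;\tX|Z_n)$ and $b_n=I(T;\tY|Z_n)$ are nonnegative.

\begin{lemma}\label{cl}
For all $n\ge0$,
\[
I(T;Z_{n+1})-I(T;Z_n)=g_n-\e_n,\qquad g_{n+1}\le g_n-2\e_n .
\]
\end{lemma}
\begin{proof}
The left side of the first identity is
\[
I(T;\tX,\tY|Z_n)=H(\tX,\tY|Z_n)-\log|E|-\log|F|=g_n-\e_n.
\]
Next, $H(\tX|Z_{n+1})\le H(\tX|Z_n,T+Y_{n+1})=H(\tX|Z_n,\tY)$, so $a_{n+1}\le a_n-\e_n$. The same holds for $b_n$.
\end{proof}

\subsection{Discussion}
The first identity is the conservation law: the informations of the plus and minus channels add up to $g_n$. The second says that the process makes progress whenever the minus channel carries information. If $g_n$ is small, the channels are extremal, since another use teaches the receiver almost nothing. What we need is to reach this state while $I(T;Z_n)$ is still small.

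For arbitrary sets, $\e_n$ can be far smaller than $g_n$, and the process can then be very slow. We will choose $E$ and $F$ so that $\e_n$ is at least a multiple of $g_n^2$.

\section{Preliminary Results}
Summary: In Section \ref{ext}, we define extremal pairs of sets and show that they remain nearly optimal among weakly dependent pairs. In Section \ref{speed}, we deduce that their polarization process converges fast. In Section \ref{rep}, we represent the outcome by characters. This gives Theorem \ref{local}, from which both applications follow.

\subsection{The extremal pairs}\label{ext}
For a set $\Gamma$ of $r\ge1$ characters of $G$ and $\rho>0$, the \emph{Bohr set} of rank $r$ and radius $\rho$ is
\[
B=\Bohr(\Gamma,\rho):=\{x\in G:\ |\gamma(x)-1|\le\rho\ \text{ for all }\gamma\in\Gamma\}.
\]
Its dilates are $B_s:=\Bohr(\Gamma,s\rho)$. They are symmetric and satisfy $B_s+B_t\subseteq B_{s+t}$. For a suitable absolute constant $C_0\ge1$, call $B$ \emph{regular} if
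\[
\bigl||B_{1+t}|-|B|\bigr|\le C_0r|t|\,|B|\qquad\text{whenever } |t|\le 1/(C_0r).
\]
The group $G$ is a regular Bohr set of rank $1$ and radius $1$, defined by the trivial character.

We use three known facts. The first two are in \cite[Section 4.4]{tv} and \cite{ss}. The third is Sanders' local version of Chang's lemma, in the form of \cite[Proposition 5.3]{ss}.

\begin{lemma}\label{bohr}
Let $B$ be a Bohr set of rank $r$ and radius $\rho\le2$.
\begin{itemize}
\item[(i)] $|B|\ge(\rho/2\pi)^r|G|$.
\item[(ii)] $B_s$ is regular for some $s\in[1/2,1]$.
\item[(iii)] Suppose that $B$ is regular, $\emptyset\ne S\subseteq B$, $\ell=\log(2|B|/|S|)$ and $0<\nu\le1$. There is a Bohr set $B^*$ of rank at most $r+C\ell$ and radius at least $c\rho\nu/(r^2\ell)$ such that $|\gamma(t)-1|\le\nu$ for every $t\in B^*$ and every character $\gamma$ with $|\E_{x\in S}\gamma(x)|\ge1/2$.
\end{itemize}
\end{lemma}
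All radii below may be taken at most $1$, since shrinking $B^*$ preserves (iii).

\begin{definition}
A function $\psi:G\to[1,\infty)$ is \emph{$M$-representable} on a set $V\subseteq G$ if there is a random subset $R$ of $G$ such that
\[
\psi(x-y)=M\,\pp(x\in R,\ y\in R)\qquad\text{for all }x,y\in V.
\]
For nonempty $E,F\subseteq G$, we write $\|\psi\|_{p;E,F}:=(\E_{x\in E,y\in F}\,\psi(x-y)^p)^{1/p}$.
\end{definition}

For the rest of this section we fix a regular Bohr set $B$ of rank $r$ and radius $\rho\le1$, and put $\kappa:=1/(C_0r)$. We also fix a function $\psi$ which is $M$-representable on $B_{1+\kappa}$ with $M\ge3$, an integer $q\ge1$, and $\theta\in(0,1)$. Put
\[
u:=1/\psi,\qquad m:=\log M,\qquad \lambda:=\frac{\theta}{2(qm+2)},\qquad \Lambda:=\frac4{\lambda\kappa}.
\]
Thus $0<u\le1$.

\begin{definition}
A set is \emph{admissible} if it is a nonempty subset of $B_{1+\kappa}$. For admissible $E$, let $e(E):=\min\{t\ge0:E\subseteq B_{1+t}\}$ and
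\[
w(E):=\log\frac{|B_{1+\kappa}|}{|E|}+\Lambda\, e(E)\ \ge 0.
\]
An admissible pair $(E,F)$ is \emph{extremal} if it minimizes
\[
J(E,F):=\E_{x\in E,y\in F}\,u(x-y)+\lambda\bigl(w(E)+w(F)\bigr).
\]
The minimum is denoted by $J^*$.
\end{definition}
The term $\Lambda e(E)$ only serves to keep extremal sets away from the boundary of $B_{1+\kappa}$. The next lemma is the sifting argument of \cite{km}, expressed through $J$.

\begin{lemma}\label{sift}
For all admissible $E,F$ and every integer $p\ge1$,
\[
J^*\le \|\psi\|_{p;E,F}^{-1}+\lambda\bigl(w(E)+w(F)\bigr)+\lambda pm .
\]
\end{lemma}
\begin{proof}
Let $R^*$ be the intersection of $p$ independent copies of $R$. Put $E'=E\cap R^*$, $F'=F\cap R^*$ and $\omega=|E'||F'|/(|E||F|)$. Since $\pp(x,y\in R^*)=(\psi(x-y)/M)^p$, we have $\E\omega=M^{-p}\|\psi\|_{p;E,F}^p\ge M^{-p}$.

Let $\E'$ denote expectation after reweighting the law of $R^*$ by $\omega/\E\omega$. Under the new law $E',F'$ are admissible. By H\"older's inequality,
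\[
\E'\,\E_{x\in E',y\in F'}\,u(x-y)=\frac{\E_{x\in E,y\in F}\,\psi(x-y)^{p-1}}{\E_{x\in E,y\in F}\,\psi(x-y)^p}\le\|\psi\|_{p;E,F}^{-1}.
\]
By Jensen's inequality, $\E'\log(1/\omega)\le\log\E'(1/\omega)\le\log(1/\E\omega)\le pm$. Moreover, $e(E')\le e(E)$ and $e(F')\le e(F)$. The lemma follows from $J^*\le\E'J(E',F')$.
\end{proof}

Take $E=F=B$ and $p=q$. By regularity $w(B)\le\log2$, so
\begin{equation}\label{start}
J^*\le\|\psi\|_{q;B,B}^{-1}+\theta/2\le 2 .
\end{equation}
In particular, an extremal pair satisfies
\begin{equation}\label{room}
e(E),\ e(F)\le \frac{2}{\lambda\Lambda}=\frac\kappa2 .
\end{equation}

We now show that dependence between $x$ and $y$ buys little. Pinsker's inequality would give an error of order $\sqrt\e$ in the next lemma. The extra factor $\sqrt{\lambda m}$ is what leads to the exponent $1/5$.

\begin{lemma}\label{robust}
Let $E,F$ be admissible, let $P$ be any distribution on $E\times F$, and let $\e=D(P\|\mu_E\times\mu_F)$. Then
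\[
\E_{(x,y)\sim P}\,u(x-y)+\lambda\bigl(w(E)+w(F)\bigr)\ \ge\ J^*-4\sqrt{\lambda m\e}.
\]
\end{lemma}
\begin{proof}
Write $Q=\mu_E\times\mu_F$, $\sigma=\sqrt{\lambda m}$ and $j=J^*-\lambda(w(E)+w(F))$, and regard $u,\psi$ as functions of $(x,y)$. By the definition of $J^*$ and Lemma \ref{sift},
\begin{equation}\label{two}
\E_Qu\ge j,\qquad \|\psi\|_{p;E,F}^{-1}\ge j-p\sigma^2\quad(p=1,2,\dots).
\end{equation}
We must show that $\E_Pu\ge j-4\sigma\sqrt\e$.

Suppose first that $\e\ge\sigma^2$. The variational formula for relative entropy gives $\E_P\log\psi\le\e/p+\log\|\psi\|_{p;E,F}$. Using Jensen's inequality and $\psi\ge1$, we get
\[
\E_Pu\ge e^{-\e/p}\,\|\psi\|_{p;E,F}^{-1}\ge \|\psi\|_{p;E,F}^{-1}-\e/p\ge j-p\sigma^2-\e/p .
\]
The choice $p=\lceil\sqrt\e/\sigma\rceil\le2\sqrt\e/\sigma$ gives $\E_Pu\ge j-3\sigma\sqrt\e$.

Suppose now that $\e<\sigma^2$. Let $\Delta=\E_Qu-j\ge0$ and $v=1/\E_Q\psi\le1$. Since $u\le1$, \eqref{two} with $p=1$ gives
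\[
\E_Q(u-v)^2\le\E_Q\frac{(u-v)^2}{u}=\E_Qu-v\le\Delta+\sigma^2 .
\]
We use the identity $P-Q=(\sqrt P-\sqrt Q)^2+2\sqrt Q(\sqrt P-\sqrt Q)$ and the standard bound $\sum(\sqrt P-\sqrt Q)^2\le\e$. By the Cauchy--Schwarz inequality,
\[
\E_Pu-\E_Qu=\sum(P-Q)(u-v)\ge-\e-2\sqrt{\e(\Delta+\sigma^2)} .
\]
As $\Delta-2\sqrt{\e\Delta}\ge-\e$, we obtain $\E_Pu\ge j-2\e-2\sigma\sqrt\e\ge j-4\sigma\sqrt\e$.
\end{proof}

\subsection{Convergence speed}\label{speed}
Given $Z_n$, the outputs $\tX,\tY$ have more entropy than $X,Y$, and they have the same difference. To use them as competitors, we must turn their distributions into sets. The following lemma, proved in the Appendix, does this. Let
\[
\xi(a):=a-\log(1+a)=\int_0^a\frac{s\,ds}{1+s}.
\]
This function is convex on $[0,\infty)$, and $\xi(a)\ge a^2/(2+2a)$.

\begin{lemma}\label{cake}
Let $f:G\to[0,1]$ have sum $s>0$. Let $\tX$ have distribution $f/s$, and put $a=H(\tX)-\log s$. Given $\tX$, let $U$ be uniform on $(0,f(\tX))$, and put $E'=\{x:f(x)>U\}$. Then $\tX$ is uniform on $E'$ given $E'$, and $\E\log(|E'|/s)\ge\xi(a)$.
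\end{lemma}

\begin{lemma}\label{fast}
Let $(E,F)$ be extremal, $\tau\in(0,1)$ and $B'=B_\delta$ with $0<\delta\le\tau^2/(24\Lambda)$. Put $K=1152\,m/(\lambda\tau^2)$. In the process of Definition \ref{proc}, there is an index $n$ such that
\[
g_n<\tau,\qquad I(T;Z_n)\le K\bigl(1+\log(K/\tau)\bigr).
\]
\end{lemma}
\begin{proof}
Fix $n$. Given $Z_n=z$, let $\pi_z$ be the law of $T$. Then $\tX$ has distribution $f_z/|E|$, where
\begin{equation}\label{fz}
f_z:=\sum_t\pi_z(t)\,1_{E+t}
\end{equation}
takes values in $[0,1]$. Apply Lemma \ref{cake} conditionally on $Z_n$ to obtain a random set $E'\ni\tX$. With independent auxiliary randomness, obtain $F'\ni\tY$ in the same way.

We have $E'\subseteq E+B_\delta$, so $e(E')\le e(E)+\delta$, and likewise for $F'$. As $\delta\le\kappa/2$, both sets are admissible by \eqref{room}. By Lemma \ref{cake} and the convexity of $\xi$,
\begin{equation}\label{gain}
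\E\bigl[w(E)+w(F)-w(E')-w(F')\bigr]\ \ge\ \xi(a_n)+\xi(b_n)-2\Lambda\delta\ \ge\ 2\xi(g_n/2)-\tau^2/12 .
\end{equation}

Let $P$ be the law of $(\tX,\tY)$ given $(Z_n,E',F')$. It is supported on $E'\times F'$. By the uniformity in Lemma \ref{cake},
\begin{align*}
\E\,D(P\|\mu_{E'}\times\mu_{F'})
&=H(\tX|Z_n,E')+H(\tY|Z_n,F')-H(\tX,\tY|Z_n,E',F')\\
&=I(\tX,E';\tY,F'|Z_n)-I(E';F'|Z_n)\ \le\ \e_n .
\end{align*}
The last step holds because, given $Z_n$, the sets $E'$ and $F'$ are obtained from $\tX$ and $\tY$ by independent randomizations.

Apply Lemma \ref{robust} to $P$ and average. Since $\tX-\tY=X-Y$ and the square root is concave,
\[
\E\,u(X-Y)+\lambda\,\E\bigl[w(E')+w(F')\bigr]\ge J^*-4\sqrt{\lambda m\e_n}.
\]
But $J^*=\E\,u(X-Y)+\lambda(w(E)+w(F))$. Comparing with \eqref{gain},
\[
2\xi(g_n/2)-\tau^2/12\le4\sqrt{m\e_n/\lambda}.
\]

Suppose that $g_n\ge\tau$. Then $2\xi(g_n/2)\ge g_n^2/(4+2g_n)\ge\tau g_n/6$, so the left side is at least $\tau g_n/12$. Squaring and using Lemma \ref{cl}, we obtain
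\begin{equation}\label{rec}
g_n^2\le 2K\e_n\le K(g_n-g_{n+1}).
\end{equation}
This gives $g_n\le K$, and also $1/g_{n+1}\ge1/g_n+1/K$ if $g_{n+1}>0$. Hence $g_k\le K/(k+1)$ as long as $g_0,\dots,g_k\ge\tau$.

The first $n$ with $g_n<\tau$ therefore satisfies $n\le K/\tau$. By Lemma \ref{cl}, $I(T;Z_n)\le\sum_{k<n}g_k\le K(1+\log(K/\tau))$.
\end{proof}

\subsection{Representation by characters}\label{rep}
The next theorem is our counterpart of the statement that extremal MACs are linear.

\begin{thm}\label{local}
Let $B$ be a regular Bohr set of rank $r$ and radius $\rho\le1$. Let $\psi$ be $M$-representable on $B_{1+1/(C_0r)}$, with $M\ge3$. Let $q\ge1$ be an integer, $\theta\in(0,1)$ and $L=2q(\log M)^2$. There are nonempty sets $E,F\subseteq G$, and a Bohr set $B^*$ of rank at most $r+C_\theta L\log L$ and radius at least $c_\theta\,\rho\,(rL)^{-3}$, such that
\[
\E_{x\in E,y\in F}\,\frac1{\psi(x-y+t)}\le\|\psi\|_{q;B,B}^{-1}+\theta\qquad\text{for all }t\in B^* .
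\]
\end{thm}
\begin{proof}
Let $(E,F)$ be extremal and let $\tau=\theta/33$. Choose $\delta$ between $\tau^2/(48\Lambda)$ and $\tau^2/(24\Lambda)$ such that $B'=B_\delta$ is regular. Since $m/\lambda\le3L/\theta$, we have $\delta\ge c_\theta/(rL)$. Lemma \ref{fast} gives $n$ with $a_n<\tau$ and $I(T;Z_n)\le\Phi$, where $\Phi=C_\theta L\log L\ge1$.

The nonnegative quantities $D(\pi_z\|\mu_{B'})$ and $H(\tX|Z_n=z)-\log|E|$ have means $I(T;Z_n)$ and $a_n$. By Markov's inequality, we can fix $z$ for which they are at most $3\Phi$ and $3\tau$ respectively. Write $\pi=\pi_z$, let $f=f_z$ be as in \eqref{fz}, and let $\|\cdot\|$ be the $\ell^2$ norm for counting measure. As $-\log f\ge1-f$,
\[
3\tau|E|\ \ge\ -\sum_x f(x)\log f(x)\ \ge\ |E|-\|f\|^2=\sum_t\pi(t)\,\|1_{E+t}-f\|^2 .
\]
Hence the set $S=\{t\in B':\|1_{E+t}-f\|^2\le6\tau|E|\}$ has $\pi(S)\ge1/2$. By data processing, $3\Phi\ge\frac12\log(|B'|/|S|)-\log2$. Thus $\log(2|B'|/|S|)\le C\Phi$.

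By Parseval's identity, $\varpi(\gamma):=|\sum_{x\in E}\gamma(x)|^2/(|G||E|)$ is a probability distribution on the characters. The mean of the vectors $1_{E+t}$, $t\in S$, is at least as close to them in mean square as $f$ is. On the Fourier side, this reads
\[
\sum_\gamma\varpi(\gamma)\bigl(1-|\E_{t\in S}\gamma(t)|^2\bigr)\le6\tau .
\]
So the characters with $|\E_{t\in S}\gamma(t)|<1/2$ have $\varpi$-measure at most $8\tau$.

Apply Lemma \ref{bohr}(iii) to $S\subseteq B'$ with $\nu=\sqrt\tau$. The resulting Bohr set $B^*$ has the stated rank and radius. For $t\in B^*$,
\[
\frac{|E\,\triangle\,(E+t)|}{|E|}=\sum_\gamma\varpi(\gamma)|\gamma(t)-1|^2\le\tau+4\cdot8\tau=\theta .
\]
The total variation distance between $\mu_E$ and $\mu_{E+t}$ is therefore at most $\theta/2$. Since $0<u\le1$,
\[
\E_{x\in E,y\in F}\,u(x-y+t)\le\E_{x\in E,y\in F}\,u(x-y)+\theta/2\le J^*+\theta/2,
\]
and \eqref{start} concludes the proof.
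\end{proof}

\subsection{Comment: relationship with entropy methods in additive combinatorics}
Several ingredients above have close precedents. The minus and plus transforms are the ``sums'' and ``fibres'' of Gowers, Green, Manners and Tao \cite{ggmt}, who test the minimizer of a penalized functional against them to prove Marton's conjecture. Raghavan \cite{ragF} tests such a minimizer against a long chain of fibres to get logarithmic growth of the entropy of sums, and from it a Bohr set. Lemma \ref{fast} is of the same kind, with repeated observations in place of repeated sums.

Obtaining almost-periods from samples with a common shift is the idea of Croot and Sisask \cite{cs}. The bound on $\e_n$ in Lemma \ref{cl} is the potential argument of correlation rounding \cite{rt}. The new step is to combine these with sifting through Lemma \ref{robust}, which yields \eqref{rec}.

\section{Main result: sets without three-term progressions}
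Call $A\subseteq G$ \emph{progression-free} if $x+y=2z$ has no solution in $A$ with $x\neq y$.

\begin{thm}\label{main}
Let $G$ be a finite abelian group of odd order $N\ge3$, and let $A\subseteq G$ be progression-free. Then
\[
|A|\le CN\exp\bigl(-c(\log N)^{1/5}(\log\log N)^{-2/5}\bigr).
\]
The same bound holds for $r_3(N)$, for every $N\ge3$.
\end{thm}

The proof iterates the following lemma.

\begin{lemma}\label{incr}
Let $|G|$ be odd and let $A\subseteq G$ be progression-free. Let $B$ be a regular Bohr set of rank $r$ and radius $\rho\le1$. Suppose that $\alpha=|A\cap B|/|B|>0$, and let $d\ge2+\log(1/\alpha)$. Then one of the following holds.
\begin{itemize}
\item[(a)] $|G|\le C\alpha^{-2}(Cr/\rho)^r$.
\item[(b)] $A$ has density at least $1.001\,\alpha$ on a translate of a regular Bohr set of rank at most $r+Cd^3\log d$ and radius between $\rho\,(rd)^{-C}$ and $1$.
\end{itemize}
\end{lemma}

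\begin{proof}[Proof of Theorem \ref{main}]
Assume that $A$ is nonempty and put $d=2+\log(N/|A|)$. Start with $B=G$ and apply Lemma \ref{incr} repeatedly, translating $A$ each time that (b) occurs. The density never exceeds $1$, so (a) occurs within $Cd$ steps.

At every step the rank is at most $Cd^4\log d$, so each step multiplies the radius by at least $d^{-C}$. The final radius is thus at least $\exp(-Cd\log d)$, and (a) gives
\[
\log N\le Cd^5(\log d)^2 .
\]
This rearranges to the stated bound. A progression-free subset of $\{1,\dots,N\}$ remains progression-free modulo $2N+1$, which gives the bound on $r_3(N)$.
\end{proof}

To prove Lemma \ref{incr}, we need the positivity argument of Kelley and Meka \cite{km}; see also \cite{bs1}. A proof is included in the Appendix. For real functions $f,h$ on $G$ and a fixed normalization $Z>0$, put
\[
f*h(x)=\frac1Z\sum_yf(y)h(x-y),\qquad f\circ h(x)=\frac1Z\sum_yf(y)h(x+y).
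\]

\begin{lemma}\label{pos}
Let $\beta$ be the law of the difference of two independent and identically distributed elements of $G$. Let $h$ be real and let $p\ge2$ be even. If $\E_{x\sim\beta}\,(h*h(t+x))^p\ge6^{-p}$ for some $t\in G$, then
\[
\|2+h\circ h\|_{L^{24p}(\beta)}\ge2^{25/24}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{incr}]
Let $\eta=10^{-3}$ and $\delta=\eta/(4C_0r)$. By Lemma \ref{bohr}(ii), choose a regular dilate $B^1$ of $B$ and a regular dilate $B^2$ of $B^1$, each by a factor in $[\delta/2,\delta]$. Let $B^3=\{2x:x\in B^2\}$. As doubling is an automorphism of $G$, this is a regular Bohr set with the same rank and radius as $B^2$, and $B^3\subseteq B^1_{2\delta}$. Let $B^4$ be a regular dilate of $B^3$ by a factor in $[\delta/2,\delta]$.

We may assume that $A$ has density at most $(1+\eta)\alpha$ on every translate of $B^1$ and of $B^2$, since otherwise (b) holds.

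\emph{Step 1: a common centre.} For $i=1,2$,
\[
\sum_{x\in B_{1+\delta}}\frac{|A\cap(x+B^i)|}{|B^i|}\ge|A\cap B|\ge(1-\eta)\alpha|B_{1+\delta}| .
\]
Hence, for some $x$, the densities of $A$ on $x+B^1$ and $x+B^2$ add up to at least $2(1-\eta)\alpha$. Each is then at least $(1-3\eta)\alpha$. Translate $A$ so that $x=0$, and put $A_i=A\cap B^i$ and $\alpha_1=|A_1|/|B^1|$.

If $|B^1|\le2\alpha_1^{-2}$, then (a) follows from Lemma \ref{bohr}(i). Assume from now on that $|B^1|>2\alpha_1^{-2}$.

\emph{Step 2: the boundary.} Let $\partial=B^1\setminus B^1_{1-2\delta}$. We have $\partial+B^2\subseteq B^1_{1+\delta}\setminus B^1_{1-3\delta}$, so $|\partial+B^2|\le\eta|B^1|$ by regularity. Averaging over the translates of $B^2$ that meet $\partial$,
\[
|A\cap\partial|\le(1+\eta)\alpha\,|\partial+B^2|\le2\eta|A_1| .
\]
Take $Z=|B^1|$, $f=1_{A_1}/\alpha_1$, $f_0=1_{B^1}$ and $h=f-f_0$. If $x\in B^1_{2\delta}$ and $y\in B^1\setminus\partial$, then $x\pm y\in B^1$. So on $B^1_{2\delta}$, the functions $f*f_0$, $f\circ f_0$ and $f_0\circ f$ take values in $[1-2\eta,1]$, and $f_0*f_0=f_0\circ f_0$ takes values in $[1-\eta,1]$. Consequently,
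\begin{equation}\label{bal}
|f*f-h*h-1|\le4\eta,\qquad |f\circ f-h\circ h-1|\le4\eta\qquad\text{on }B^1_{2\delta}.
\end{equation}

\emph{Step 3: a large moment.} For $z\in A_2$, the equation $x+y=2z$ has at most one solution in $A_1^2$. Thus $f*f(2z)\le1/(\alpha_1^2|B^1|)\le1/2$, and $h*h(2z)\le-1/3$ by \eqref{bal}. These points $2z$ make up at least a fraction $\alpha/2$ of $B^3$.

Let $p$ be the least even integer with $2^p\ge4/\alpha$, and let $\beta$ be the law of the difference of two independent uniform elements of $B^4$. Since $\beta$ is supported on $B^3_{2\delta}$,
\[
\frac\alpha2\,3^{-p}|B^3|\le\sum_{v\in B^3}(h*h(v))^p\le\sum_{t\in B^3_{1+2\delta}}\E_{x\sim\beta}\,(h*h(t+x))^p .
\]
As $|B^3_{1+2\delta}|\le2|B^3|$, the hypothesis of Lemma \ref{pos} holds. Put $q=24p\le Cd$ and $\psi=1+f\circ f$. The support of $\beta$ lies in $B^3\subseteq B^1_{2\delta}$, so Lemma \ref{pos} and \eqref{bal} give
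\[
\|\psi\|_{q;B^4,B^4}\ge2^{25/24}-4\eta\ge2.05 .
\]

\emph{Step 4: the increment.} For $x,y\in B^1_{2\delta}$,
\[
\psi(x-y)=1+\frac{|\{s\in B^1_{1+2\delta}:\ x+s\in A_1,\ y+s\in A_1\}|}{\alpha_1^2|B^1|}.
\]
Let $M=3\alpha_1^{-2}$. Define a random set $R$ as follows. Take $R=G$ with probability $1/M$. For each $s\in B^1_{1+2\delta}$, take $R=A_1-s$ with probability $1/(M\alpha_1^2|B^1|)$. These probabilities add up to at most $1$, because $|B^1_{1+2\delta}|\le2|B^1|$; with the remaining probability take $R=\emptyset$. This shows that $\psi$ is $M$-representable on $B^1_{2\delta}$, which contains $B^4_{1+1/(C_0r)}$.

Apply Theorem \ref{local} to $B^4$ with $\theta=0.002$. Here $L=2q(\log M)^2\le Cd^3$. After passing to a regular dilate, we obtain a regular Bohr set $B^*$ with the rank and radius required in (b), and sets $E,F$, such that
\[
\E_{x\in E,\,y\in F,\,t\in B^*}\,\frac1{\psi(x-y+t)}\le\frac1{2.05}+0.002\le0.49 .
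\]
By Jensen's inequality, the corresponding average of $\psi$ is at least $2.04$. So for some $v\in G$,
\[
1.04\le\E_{t\in B^*}\,f\circ f(v+t)=\frac1{\alpha_1}\,\E_{y\in A_1}\frac{|A_1\cap(y+v+B^*)|}{|B^*|}.
\]
Hence $A$ has density at least $1.04\,\alpha_1\ge1.03\,\alpha$ on a translate of $B^*$, and (b) holds.
\end{proof}

\section{Bohr Sets in Fourfold Sumsets}
The case $q=1$ of Theorem \ref{local} gives the second application.

\begin{thm}\label{bog}
Let $A$ be a subset of density $\alpha>0$ of a finite abelian group $G$, and let $d=2+\log(1/\alpha)$. Then $A+A-A-A$ contains a Bohr set of rank at most $Cd^2\log d$ and radius at least $c\,d^{-6}$.
\end{thm}
\begin{proof}
Let $\psi(x)=1+3|A\cap(A+x)|/(\alpha^2|G|)$ and $M=1+3\alpha^{-2}$. Take $R=G$ with probability $1/M$, and let $R$ be a uniformly random translate of $A$ otherwise. This shows that $\psi$ is $M$-representable on $G$. Moreover, $\|\psi\|_{1;G,G}=4$.

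Apply Theorem \ref{local} with $B=G$, $q=1$ and $\theta=1/5$, so that $L\le Cd^2$. Since $\psi=1$ outside $A-A$, for each $t\in B^*$ at least $55\%$ of the pairs $(x,y)\in E\times F$ satisfy $x-y+t\in A-A$. This holds in particular for $t=0$. So for each $t\in B^*$, some pair has both $x-y$ and $x-y+t$ in $A-A$. Subtracting gives $t\in A+A-A-A$.
\end{proof}

\section{Discussion}
We have used the conservation law of the polar transform, together with the principle that extremal channels are linear, to produce Bohr sets. For a general pair of sets the polarization process may be slow. For an extremal pair, a slow process would yield a better pair, and this forces the decay $g_n\le K/(n+1)$.

The exponent $1/5$ comes from five factors of $d$. The quantity $L$ contributes three: one from the moment $q$, one from the initial sifting, and one from the repair in Lemma \ref{robust}. The number of increments contributes one factor to the rank and one to the logarithm of the radius. We do not know whether any of these can be removed, and the gap to Behrend's exponent $1/2$ remains open. Likewise, Theorem \ref{bog} falls short of the rank $O(d)$ asked for by the polynomial Bogolyubov conjecture.

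\appendix
In this section, we prove Lemma \ref{cake} and Lemma \ref{pos}.

\begin{proof}[Proof of Lemma \ref{cake}]
The pair $(\tX,U)$ is uniform on $\{(x,v):0<v<f(x)\}$, for the product of counting and Lebesgue measures. Hence $\tX$ is uniform on $E'$ given $U$, and therefore also given $E'$. The variable $U$ has density $k(v)=|\{x:f(x)>v\}|/s$ on $(0,1)$, and $k(U)=|E'|/s$.

We have $a=-\E\log f(\tX)\ge0$ and $\E\log U=\E\log f(\tX)-1=-(1+a)$. Compare $k$ with the probability density $bv^{b-1}$ on $(0,1)$, where $b=1/(1+a)$. Since relative entropy is nonnegative,
\[
\E\log k(U)\ge\log b+(b-1)\,\E\log U=a-\log(1+a).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{pos}]
Write $h*h=\sum_\gamma c_\gamma\gamma$. Since $h$ is real, $h\circ h=\sum_\gamma|c_\gamma|\gamma$. Also $\E_\beta\gamma\ge0$ for every character $\gamma$, as it is the squared modulus of a Fourier coefficient.

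Expanding powers shows that $\E_\beta(h\circ h)^j\ge0$ for all integers $j\ge0$. Together with the triangle inequality, it also shows that
\[
\E_\beta(h\circ h)^p\ge\E_{x\sim\beta}\,(h*h(t+x))^p\ge6^{-p}.
\]
Let $q=24p$. Keeping one term of the binomial expansion,
\[
\E_\beta(2+h\circ h)^q\ge\binom qp2^{q-p}\,6^{-p}\ge2^q\Bigl(\frac{q}{12p}\Bigr)^p=2^{q+p}.
\]
Taking $q$-th roots gives the claim.
\end{proof}

\end{document}
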